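# Optimal Errors and Specialization Transitions in Neural Networks of Extensive Width

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Bayes-optimal learning of a fully connected neural network whose widths grow with the input dimension, from a number of samples proportional to the number of weights. Rigorous results in this regime were limited to one hidden layer with a quadratic activation. We prove single-letter formulas for the mutual information and the optimal generalization error in three situations:

- one hidden layer of extensive width with an odd activation, such as tanh or sign;
- one hidden layer of sublinear width with a general activation, ReLU included;
- any number of layers of extensive width, when the activations have no linear Hermite component and the last one has no quadratic component.

For the remaining networks with one hidden layer of extensive width, such as ReLU networks, we prove an exact reduction to a Gaussian matrix denoising problem. The formulas establish the first-order specialization transition predicted in statistical physics. They cover discrete and continuous weights, regression and classification.

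Part I presents the model, the results and the ideas of the proof. Part II contains the complete proofs.

# Part I. Main part

## 1 Introduction

How many examples are needed to learn a neural network to a given accuracy? The teacher–student model [2] makes this question precise. The teacher has input dimension $k_0=d$ and $L$ hidden layers of widths $k_1,\dots,k_L$. We write $k=k_L$. Its weight matrices $W^\ell\in\mathbb R^{k_\ell\times k_{\ell-1}}$ have i.i.d. entries of law $P_0$. With $A^\ell=W^\ell/\sqrt{k_{\ell-1}}$, it computes
$$
u^0=x,\qquad z^\ell=A^\ell u^{\ell-1},\qquad u^\ell=\sigma_\ell(z^\ell),\qquad f_W(x)=\frac1{\sqrt k}\sum_{i=1}^k v_iu^L_i . \tag{1}
$$
The student receives $n$ independent inputs $x_\mu\sim\mathcal N(0,I_d)$ and the labels
$$
Y_\mu=\varphi\big(f_W(x_\mu),\zeta_\mu\big)+\sqrt\Delta\,Z_\mu . \tag{2}
$$
Here the $\zeta_\mu$ are i.i.d. and the $Z_\mu$ are standard Gaussian. We call $P_{\rm out}$ the channel from $f_W(x_\mu)$ to $Y_\mu$. The student knows the architecture, $P_0$, $P_{\rm out}$ and the readouts $v_i$.

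The number of unknown weights is $N=\sum_\ell k_\ell k_{\ell-1}$. We let $d$ and all widths diverge with $n/N\to\alpha>0$. Earlier work falls into four groups.

a) *Narrow networks.* Barbier, Krzakala, Macris, Miolane and Zdeborová [1] found the mutual information and the optimal errors of a single neuron. Aubin et al. [3] extended the formula to a fixed number of hidden units. The limit of many units has been studied since Schwarze [4], by formal expansions made after $d\to\infty$.

b) *Deep networks with known weights.* When only the input is unknown, the mutual information was obtained in [5, 6]. No weights are learned in that problem.

c) *Wide networks with few samples.* For $n$ proportional to $d$, the network is equivalent to a single noisy neuron. This was conjectured in [7] and proved in [8].

d) *Wide networks with $n$ proportional to $N$.* One hidden layer with quadratic activation was solved in [9], and rigorously in [10]. That model depends on a single matrix, and with Gaussian weights its hidden units cannot be identified. Barbier, Camilli, Nguyen, Pastore and Skerk [11, 12] treated other activations and deeper networks by the replica method, combined with further approximations. They predict a *specialization transition*, at which the student starts to recover individual hidden units. Nguyen and Barbier [13] give a heuristic cavity derivation in a related setting, and leave open the control of the correlations created by the posterior.

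Two obstacles separate the narrow networks of a) from those of d). The overlap between teacher and student becomes a matrix with as many entries as there are weights, so the concentration results of [1, 14] no longer apply. One must also find the joint law of the outputs of several posterior samples, although nothing is known in advance about their dependence.

This paper overcomes both obstacles. To our knowledge it gives the first rigorous Bayes-optimal learning curves in regime d) for a non-quadratic activation, and the first for more than one hidden layer.

## 2 Main results

This section describes the formulas. The hypotheses and formal statements are in Section 4.

### 2.1 Architectures and order parameters

Expand the centred and normalized activations in Hermite polynomials, $\sigma_\ell=\sum_{p\ge1}c_{\ell,p}\mathrm{He}_p/\sqrt{p!}$. We omit $\ell$ when $L=1$. We consider three regimes.

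- **(A)** $L=1$, $k/d\to\gamma\in[0,\infty)$, and either $c_2=0$ or $\gamma=0$.
- **(B)** $L\ge2$, $k_\ell/d\to\gamma_\ell\in(0,\infty)$, $c_{\ell,1}=0$ for all $\ell$, and $c_{L,2}=0$.
- **(C)** $L=1$, $k/d\to\gamma\in(0,\infty)$ and $c_2\neq0$.

Together, (A) and (C) cover all activations for one hidden layer. Regime (B) contains the class of activations for which [12] treats arbitrary depth.

Let $\pi_v$ be the limiting fraction of readouts equal to $v$. We split the weights into *blocks* $\Phi_j$. Each layer $\ell<L$ is one block. For each value $v$, the rows of $W^L$ with readout $v$ form one block. Block $j$ holds a limiting fraction $\beta_j$ of the weights, and we set $\rho_j=1$.

In regime (C) we add one more index $j=S$, with
$$
S=\frac{A^{\mathsf T}\mathrm{diag}(v_i)A}{\sqrt k},\qquad \Phi_S=\sqrt N\,S,\qquad \beta_S=1,\qquad \rho_S=1+\gamma\Big(\sum_v\pi_vv\Big)^2 .
$$
The order parameter is a vector $q\in\prod_j[0,\rho_j]$, with one overlap per index.

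Put $g_\ell(t)=\sum_pc_{\ell,p}^2t^p$, where the sum runs over $p\ge2$ in (A) and (B), and over $p\ge3$ in (C). The overlap of the two network *functions* is
$$
K(q)=\begin{cases}
c_1^2+\sum_v\pi_vv^2g(q_v)&\text{in (A)},\\
\sum_v\pi_vv^2g_L(q_v\kappa_{L-1}),\quad \kappa_0=1,\ \ \kappa_\ell=g_\ell(q_\ell\kappa_{\ell-1})&\text{in (B)},\\
c_1^2+c_2^2q_S+\sum_v\pi_vv^2g(q_v)&\text{in (C)}.
\end{cases}\tag{3}
$$
Its maximum $\rho=K((\rho_j)_j)$ is the limiting variance of $f_W(x)$. In (A) and (B), $\rho=1$.

### 2.2 The mutual information

Two auxiliary channels enter the formula. In the first, $V$ and $G$ are independent standard Gaussians and $\tilde Y\sim P_{\rm out}(\cdot\,|\sqrt K\,V+\sqrt{\rho-K}\,G)$. We set
$$
I_{\rm out}(K)=I(G;\tilde Y\,|\,V),\qquad \mathcal E(K)=\mathbb E\big(\tilde Y-\mathbb E[\tilde Y|V]\big)^2 .
$$
In the second, the $\Phi_j$ are observed in independent standard Gaussian noise:
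$$
I_{\rm den}(r)=\lim_{N\to\infty}\frac1N\,I\big(W;(\sqrt{r_j}\,\Phi_j+Z_j)_j\big). \tag{4}
$$
In (A) and (B) this is simply $\sum_j\beta_jI_{P_0}(r_j)$, where $I_{P_0}(r)=I(w;\sqrt r\,w+Z)$ for $w\sim P_0$. In (C) it is the mutual information of matrix denoising with side information on the factor. The functions in (4) are uniformly Lipschitz, so they converge along subsequences. *In regime (C), all statements hold along any such subsequence.*

We prove that the mutual information per weight converges to
$$
i(\alpha)=\min_q\big\{\mathcal C(q)+\alpha I_{\rm out}(K(q))\big\},\qquad
\mathcal C(q)=\sup_{r\ge0}\Big\{I_{\rm den}(r)-\frac12\sum_j\beta_jr_j(\rho_j-q_j)\Big\}. \tag{5}
$$
For Gaussian weights in (A) and (B), $\mathcal C(q)=-\frac12\sum_j\beta_j\,(q_j+\ln(1-q_j))$.

### 2.3 Optimal generalization error

For all but countably many $\alpha$, all minimizers in (5) have the same value $K^*(\alpha)$ of $K$. The smallest mean-square error with which any method can predict a new label then converges to $\mathcal E(K^*(\alpha))$.

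The results have three limitations. In (C) we do not compute $I_{\rm den}$, and we do not prove the approximate closed form proposed in [11]. Deep networks whose activations have a linear component are not covered. We make no claim about efficient algorithms.

## 3 Application to learning

**The fully connected committee machine.** Take $\sigma=\varphi=\mathrm{sign}$, $\Delta=0$, $v_i=1$ and Gaussian weights. Let $H_2$ be the binary entropy and $\mathcal N(\cdot)$ the Gaussian distribution function. Then $K(q)=\frac2\pi(1+\arcsin q-q)$ and
$$
i(\alpha)=\min_{0\le q<1}\Big\{-\frac{q+\ln(1-q)}2+\alpha\,\mathbb E H_2\Big(\mathcal N\Big(V\sqrt{\tfrac{K(q)}{1-K(q)}}\Big)\Big)\Big\}.
$$
This does not depend on $\gamma$. The large-width theory of [3, 4] therefore remains exact for widths proportional to $d$. Its transition was located numerically near $\alpha=7.65$ in [3].

**Regression.** For $\varphi(z)=z$ we have $I_{\rm out}(K)=\frac12\ln(1+(\rho-K)/\Delta)$, and the optimal error is $\Delta+\rho-K^*$. For a tanh network, Corollary 1 below shows that the error stays at $\Delta+1-c_1^2$ up to a threshold and then drops discontinuously. Below that threshold no method beats the best linear predictor.

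**ReLU networks.** At sublinear width, (5) is explicit. At extensive width with Gaussian weights, Corollary 1 gives $q_v=0$ for small $\alpha$. The Hermite components of order at least three then act as Gaussian noise of variance $g(1)$, and only the rotationally invariant denoising problem of [9, 10] remains. This is the universal phase predicted in [11]. It ends at a finite $\alpha$.

**Deep networks.** In (B), $K(q)=0$ as soon as the overlaps of one layer vanish, while every positive overlap has a positive cost. A minimizer is therefore either zero or non-zero in every layer. All layers begin to specialize at the same threshold.

## 4 Methods and proofs

### 4.1 Main theorems

We assume one of the regimes (A), (B), (C), together with the following hypotheses.

- **(h1)** $P_0$ is sub-Gaussian, with mean $0$ and variance $1$.
- **(h2)** Each $\sigma_\ell$ is continuous almost everywhere and polynomially bounded, with $\mathbb E\sigma_\ell(G)=0$ and $\mathbb E\sigma_\ell(G)^2=1$.
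- **(h3)** The readouts take finitely many values $v$, with limiting fractions $\pi_v>0$ and $\sum_v\pi_vv^2=1$. If $L\ge2$, then $\sum_iv_i=O(\sqrt k)$.
- **(h4)** For almost every $\zeta$, $\varphi(\cdot,\zeta)$ is continuous almost everywhere. Either $\Delta>0$ and $|\varphi(z,\zeta)|\le C(1+|z|)$, or $\Delta=0$ and $\varphi$ takes finitely many values.
- **(h5)** For some $y$, the function $P_{\rm out}(y|\cdot)$ is not almost everywhere constant.

If $\sigma_L$ is odd and $P_0$ is symmetric, the signs of the readouts can be changed freely, so the last condition of (h3) is no restriction. Let $\mathcal D_0=(x_\mu,Y_\mu)_{\mu\le n}$.

**Theorem 1 (Mutual information).** *For every $\alpha>0$, $\ \frac1NI(W;\mathcal D_0)\to i(\alpha)$.*

**Theorem 2 (Optimal errors).** *Let $\alpha>0$ be a point where the concave function $i$ is differentiable. Then all minimizers in (5) have the same value $K^*$ of $K$, and*
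$$
\mathbb E\big(Y_{\rm new}-\mathbb E[Y_{\rm new}\,|\,\mathcal D_0,x_{\rm new}]\big)^2\longrightarrow\mathcal E(K^*).
$$
*In (A) and (B), if the minimizer $q^*$ is unique, then for every block $j$*
$$
\lim_{h\downarrow0}\ \lim_{N\to\infty}\frac1{\beta_jN}\,\mathrm{mmse}\big(\Phi_j\,\big|\,\mathcal D_0,(\sqrt{h_i}\,\Phi_i+Z_i)_i\big)=1-q_j^*,
$$
*where $h$ avoids a Lebesgue-null set.*

The vanishing side information in the last formula breaks the symmetries among the hidden units.

**Corollary 1 (Specialization transition).** *Assume $g_L\ne0$. Assume also that $c_{L,2}=0$, or that we are in (C) with Gaussian weights. Write $q_{\max}=\max_vq_v$.*

1. *There is $c>0$ such that every minimizer has $q_{\max}=0$ or $q_{\max}\ge c/\alpha$. Only the first case occurs for small $\alpha$, and only the second for large $\alpha$.*
2. *In (A) and (B) there is $\alpha_{\rm sp}\in(0,\infty)$ such that $K^*=K(0)$ for $\alpha<\alpha_{\rm sp}$, and $K^*$ jumps upward at $\alpha_{\rm sp}$.*

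### 4.2 Ideas of the proof

**Geometry of typical networks.** Each posterior sample has the prior as its marginal law. It is therefore enough to prove statements about *all* tuples of typical networks, whatever their dependence. We show that their outputs are jointly Gaussian. We also show that the covariance depends only on the macroscopic entries of the overlap matrices, and on the linear and quadratic parts. The Gaussian limit uses small contractions, as in [19]. The covariance uses bounds on graph sums related to those of Mingo and Speicher [17] and of Gorini, Jones, Kunisky and Pesenti [18].

**Concentration of large overlap matrices.** As in [1, 14], we add weak Gaussian observations of the weights. The macroscopic entries of a $k\times k$ overlap matrix can be detected by $e^{o(N)}$ linear tests. Naming the worst test costs $o(N)$ nats, which cannot change the estimation error at a generic signal-to-noise ratio. Combined with concentration of the free entropy, this controls all tests at once. It is the main new step.

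**Matching bounds.** These two steps give the information carried by one more sample, in the form of a first-order differential equation. This is the Hamilton–Jacobi viewpoint of [15, 16]. Our lower bound is a variational version of the adaptive path of [1]. Our upper bound uses the monotonicity of the overlaps, as [6] does, here through the Harris inequality.

# Part II. Supplementary information

## 1 Setting

### 1.1 Notation and quoted results

We write $|\cdot|$ and a dot for the Euclidean norm and scalar product of vectors, matrices and tensors. For matrices, $\|\cdot\|$ is the operator norm. For functions of a Gaussian variable, $\|\cdot\|$ and $(\cdot,\cdot)$ are the $L^2$ norm and scalar product. Constants $C,c$ do not depend on $N$. We set $\Phi=(\Phi_j)_j$ and $e_j(q)=\beta_j(\rho_j-q_j)/2$. The dimension of $\Phi$ is $O(N)$.

We use the following known facts.

- **(F1)** [20, 21] Let $X$ be square integrable, and let $Z$ be standard Gaussian and independent of $(X,\mathcal F)$. The function $R\mapsto I(X;R^{1/2}X+Z\,|\,\mathcal F)$ is concave on positive semidefinite matrices. Its gradient is $\frac12\mathbb E\,\mathrm{Cov}(X|\mathcal F,R^{1/2}X+Z)$, which is non-increasing in $R$.
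- **(F2)** [1, Appendices A.3 and B.2] $I_{\rm out}$ is continuous, concave and non-increasing on $[0,\rho]$, with $I_{\rm out}(\rho)=0$. Under (h5) it is strictly decreasing. Also, $I(X;X+Z)$ is continuous in the law of $X$ for the Wasserstein distance $W_2$.
- **(F3)** (Marton; see [22].) Under a product measure on $\mathbb R^N$, two sets of probability at least $e^{-\eta N}$ contain points that differ in at most $\sqrt{2\eta}\,N$ coordinates.
- **(F4)** (Harris; see [22].) Bounded non-decreasing functions of independent real variables are non-negatively correlated.

### 1.2 Typical teachers

When $L=1$, put $\theta=A^{\mathsf T}(v_i)_i/\sqrt k$. Let $\mathcal G^0_N$ be the set of weights such that the sum of the fourth powers of the entries is at most $CN$ and, for all $\ell$,
$$
\|A^\ell\|\le C,\qquad \max_{i,j}|A^\ell_{ij}|\le\epsilon_N,\qquad \max_{i,j}|(A^\ell A^{\ell\,\mathsf T}-I)_{ij}|\le\epsilon_N .
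$$
We also require:

- $\big||\theta|-1\big|\le\epsilon_N$ if $L=1$;
- $\|AA^{\mathsf T}-I\|\le\epsilon_N$ if $\gamma=0$;
- $\big||S|^2-\rho_S\big|\le\epsilon_N$ in (C).

For $C$ large and $\epsilon_N\to0$ slowly, $\mathbb P(\mathcal G_N^0)\to1$. For $S$, note that $|S|^2=k^{-1}\sum_{i,j}v_iv_j(A_i\cdot A_j)^2$, where the $A_i$ are the rows of $A$. This has mean $\rho_S+o(1)$ and variance $O(1/d)$. The other conditions follow from the law of large numbers and standard sub-Gaussian bounds [23].

Let $\mathcal B_\ell$ be the set of $k_\ell\times k_\ell$ signed permutation matrices. If $\gamma=0$, add to it a $\frac12$-net of the operator-norm unit ball, with at most $5^{k^2}$ elements. In all cases $\ln|\mathcal B_\ell|=o(N)$. Define
$$
\nu(M)=\frac1{k_\ell}\max_{B\in\mathcal B_\ell}|B\cdot M|\ \le\ \frac{|M|}{\sqrt{k_\ell}} .
$$
Let $D^\ell(q)$ be the diagonal matrix whose $i$-th entry is $q_j$ when row $i$ of $W^\ell$ lies in block $j$.

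A *relabelling* permutes the hidden units within each layer and preserves the readouts. It leaves the prior, $f_W$, $\theta$ and $S$ unchanged.

**Proposition 1 (Geometry of typical networks).** *There are sets $\mathcal G_N\subset\mathcal G_N^0$, invariant under relabelling and with $\mathbb P(\mathcal G_N)\to1$, such that the following holds for arbitrary sequences of weights in $\mathcal G_N$.*

*(i) If the Gram matrix of $f_{W^{(1)}},\dots,f_{W^{(r)}}$ converges, then $(f_{W^{(a)}}(x))_{a\le r}$ converges in law to the centred Gaussian vector with that covariance.*

*(ii) Suppose $\nu(A^\ell A'^{\ell\,\mathsf T}-D^\ell(q))\to0$ for all $\ell$. Suppose also $|\theta-\theta'|\to0$ if $L=1$, and $S\cdot S'\to q_S$ in (C). Then $(f_W,f_{W'})\to K(q)$.*

*Moreover, the variables $f_W(x)^2$ are uniformly integrable under the prior.*

The proof is in the Appendix.

If $L=1$, we partition $\mathcal G_N$ into *cells*, according to the point nearest to $\theta$ in a $k^{-1}$-net of the ball of radius $2$. There are at most $(5k)^d=e^{o(N)}$ cells. If $L\ge2$, $\mathcal G_N$ is the only cell.

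We discard the cells of probability less than $e^{-d}(5k)^{-d}$. The remaining cells are invariant under relabelling, each has probability $e^{-o(N)}$, and their total probability tends to $1$.

Uniformly on the cells, $|\Phi_j|^2/N\to\beta_j\rho_j$, and $\|f_W\|^2\to\rho$ by (ii). Suppose now that $W$ and $W'$ lie in the same cell and differ in $o(N)$ entries. The fourth-power bound gives $|W-W'|^2=o(N)$. Then (ii) applies with $q_j=\rho_j$, and
$$
|\Phi(W)-\Phi(W')|^2=o(N),\qquad \|f_W-f_{W'}\|\to0. \tag{6}
$$
The first relation holds on all of $\mathcal G_N^0$.

## 2 Proof of the replica formula

### 2.1 The perturbed problem

Until Section 2.6 we make two simplifications. First, the channel is *simple*: its alphabet is finite, $P_{\rm out}(y|z)\ge c>0$, and $P_{\rm out}(y|\cdot)$ is continuous almost everywhere. Second, $W$ has the law $\Pi_N$ obtained by conditioning the prior on a cell. The sequence of cells is arbitrary.

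For $h=(h_j)\ge0$, the data $\mathcal D$ consist of $\mathcal D_0$ and the observations $\sqrt{h_j}\,\Phi_j+Z_j$. We write $\langle\cdot\rangle$ for the posterior mean. *Replicas* are conditionally independent samples from the posterior, and the teacher is one of them.

Put $I_N(n/N,h)=I(W;\mathcal D)/N$, interpolated linearly in the first variable. Its increments in $n$ are
$$
\frac1N\big[H(Y_{\rm new}|\mathcal D,x_{\rm new})-H(Y_{\rm new}|W,x_{\rm new})\big]. \tag{7}
$$
They decrease with $n$, so $I_N$ is concave in $\alpha$. It is concave in $h$ by (F1), and it is uniformly Lipschitz. Let $I(\alpha,h)$ be any subsequential limit. We will show that
$$
I(\alpha,h)=i(\alpha,h):=\min_q\sup_{r\ge0}\big\{I_{\rm den}(h+r)-r\cdot e(q)+\alpha I_{\rm out}(K(q))\big\}. \tag{8}
$$

### 2.2 Concentration of the free entropy

Let $M$ be a linear map of norm at most $C$ into a space of dimension at most $CN$. Define
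$$
\Lambda_M=\ln\int\Pi_N(dw)\prod_{\mu\le n}P_{\rm out}(Y_\mu|f_w(x_\mu))\;e^{Z\cdot M(\Phi(w)-\Phi(W))-\frac12|M(\Phi(w)-\Phi(W))|^2}.
$$
For $n\le CN$ we have $|\Lambda_M|\le C(N+\sqrt N|Z|)$.

**Lemma 1.** *For every $\epsilon>0$ there is $\eta>0$ such that, for large $N$ and uniformly in $M$ and $n\le CN$,*
$$
\mathbb P(|\Lambda_M-\mathbb E\Lambda_M|>\epsilon N)\le e^{-\eta N}.
$$
*For $n=0$ this also holds when the prior is conditioned on $\mathcal G_N^0$ only.*

*Proof.* Fix $W$. The function $\Lambda_M$ is $C\sqrt N$-Lipschitz in $Z$, and changing one sample changes it by at most $\ln(1/c)$. Gaussian concentration and the bounded differences inequality give the stated bound around $\bar\Lambda(W)=\mathbb E[\Lambda_M|W]$.

Let $W,W'$ in the cell differ in $o(N)$ entries. Use the same inputs and the same $Z$ for both, and couple each pair of labels maximally. By (6) and Proposition 1(i), $(f_W(x),f_{W'}(x))$ tends in law to $(\sqrt\rho\,G,\sqrt\rho\,G)$. Since $P_{\rm out}(y|\cdot)$ is continuous almost everywhere, $o(N)$ labels differ on average. Together with (6), this gives $|\bar\Lambda(W)-\bar\Lambda(W')|=o(N)$.

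Let $\lambda$ be a median of $\bar\Lambda$. The subsets $\{\bar\Lambda\le\lambda\}$ and $\{\bar\Lambda\ge\lambda+\epsilon N\}$ of the cell are therefore at Hamming distance at least $c(\epsilon)N$. The first has prior probability $e^{-o(N)}$. By (F3), the second is exponentially small, also under $\Pi_N$. The lower tail is treated in the same way. The bound on $|\Lambda_M|$ lets us replace the median by the mean.

For $n=0$ only the first relation in (6) is used. ∎

We deduce the initial condition
$$
I(0,h)=I_{\rm den}(h). \tag{9}
$$
Indeed, conditioning on $\mathcal G_N^0$ changes the mutual information in (4) by $o(N)$, because $\mathbb E|\Phi|^4=O(N^2)$. For that prior, with $n=0$ and $M=\mathrm{diag}(\sqrt{h_j})$, the information density is $-\Lambda_M$.

The mutual information given a cell equals $\mathbb E[-\Lambda_M|\text{cell}]$ minus the relative entropy of the conditioned law of the observations with respect to the unconditioned one. This relative entropy is at most $\ln(1/\mathbb P(\text{cell}))=o(N)$. Finally, $\mathbb E[\Lambda_M|\text{cell}]=\mathbb E\Lambda_M+o(N)$ by Lemma 1.

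### 2.3 Overlap concentration

Define $q_j(\alpha,h)=\limsup_N\mathbb E|\langle\Phi_j\rangle|^2/(\beta_jN)\in[0,\rho_j]$. This is non-decreasing in every coordinate of $h$.

Call $(\alpha,h)$ *regular* if all its coordinates are positive and $I(\alpha,\cdot)$ is differentiable at $h$. For each $\alpha>0$, almost every $h$ gives a regular point. At a regular point the gradients of the concave functions $I_N(\alpha,\cdot)$ converge. By (F1), the limsup above is then a limit and
$$
\nabla_hI(\alpha,h)=e(q(\alpha,h)).
$$

**Proposition 2.** *At a regular point, two replicas satisfy $(f_W,f_{W'})\to K(q(\alpha,h))$ in probability.*

*Proof.* Let $\Sigma=\mathrm{Cov}(\Phi|\mathcal D)$ and $\bar\Sigma=\mathbb E\Sigma$. Let $\bar\Sigma_\delta\preceq\bar\Sigma$ be the same matrix when every $h_j$ is increased by $\delta$. The supergradients of a concave function converge to its gradient at a point of differentiability. Hence
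$$
\omega(\delta):=\limsup_N\frac1N\mathrm{tr}(\bar\Sigma-\bar\Sigma_\delta)\xrightarrow[\delta\to0]{}0. \tag{10}
$$

Let $B\in\mathcal B_\ell$ act on $\Phi$ by $W^\ell\mapsto BW^\ell$, and by zero on the other components. Then $\Phi\cdot B\Phi'=k_{\ell-1}\,B\cdot(A^\ell A'^{\ell\,\mathsf T})$. Let $\mathcal B$ be the family of all these operators, together with the projection on $\Phi_S$ in (C). It consists of $e^{o(N)}$ contractions. By the definition of $\mathcal G_N^0$, $\Phi\cdot B\Phi$ is constant on the cell up to $o(N)$, uniformly in $B$.

*Step 1: thermal fluctuations.* Let $(U_a)$ be the list of the vectors $\pm B\Phi'$ and $\pm B^{\mathsf T}\langle\Phi\rangle$, for $B\in\mathcal B$. They are functions of $(\mathcal D,W')$ with norm at most $C\sqrt N$. Let $a^*$ maximize $(\Phi-\langle\Phi\rangle)\cdot U_a$. Its entropy is $o(N)$.

Let $Y'=\sqrt\delta\,\Phi+Z'$, with fresh noise. By (F1), and because $W'$ is independent of $(W,Y')$ given $\mathcal D$,
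$$
\frac\delta2\,\mathrm{mmse}(\Phi|\mathcal D,W',a^*)\ \ge\ I(\Phi;Y'|\mathcal D,W',a^*)\ \ge\ I(\Phi;Y'|\mathcal D)-H(a^*)\ \ge\ \frac\delta2\,\mathrm{tr}\,\bar\Sigma_\delta-o(N).
$$
Put $\hat\Phi=\mathbb E[\Phi|\mathcal D,W',a^*]$. Then
$$
\mathbb E|\hat\Phi-\langle\Phi\rangle|^2=\mathrm{tr}\,\bar\Sigma-\mathrm{mmse}(\Phi|\mathcal D,W',a^*)\le N\omega(\delta)+o(N).
$$
This is $o(N)$ by (10). The Cauchy–Schwarz inequality gives
$$
\mathbb E\max_a(\Phi-\langle\Phi\rangle)\cdot U_a=\mathbb E\,(\hat\Phi-\langle\Phi\rangle)\cdot U_{a^*}=o(N).
$$
Using also the symmetry between the replicas, we obtain
$$
\mathbb E\max_{B\in\mathcal B}\big|\Phi\cdot B\Phi'-\langle\Phi\rangle\cdot B\langle\Phi\rangle\big|=o(N). \tag{11}
$$

*Step 2: fluctuations in the data.* Let $T$ range over the identity and the operators $\frac12I\pm\frac14(B+B^{\mathsf T})$, so that $0\preceq T\preceq I$. Let $J_T(\mathcal D)$ be the mutual information between $\Phi$ and $\sqrt\delta\,T^{1/2}\Phi+Z'$ under the posterior given $\mathcal D$. By (F1),
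$$
J_T\le\frac\delta2\mathrm{tr}(T\Sigma),\qquad
\mathbb EJ_T\ge\frac\delta2\mathrm{tr}(T\bar\Sigma_\delta)\ge\frac\delta2\big[\mathrm{tr}(T\bar\Sigma)-\mathrm{tr}(\bar\Sigma-\bar\Sigma_\delta)\big].
$$
Moreover $J_T=\mathbb E[\Lambda_M-\Lambda_{M_T}|\mathcal D]$, where $M=\mathrm{diag}(\sqrt{h_j})$ and $M_T$ stacks $M$ and $\sqrt\delta\,T^{1/2}$. Lemma 1 and a union bound give $\mathbb E\max_T|J_T-\mathbb EJ_T|=o(N)$.

Consequently $\mathrm{tr}\,T(\Sigma-\bar\Sigma)\ge-R$ for all $T$ simultaneously, where
$$
R=\mathrm{tr}(\bar\Sigma-\bar\Sigma_\delta)+\frac2\delta\max_T|J_T-\mathbb EJ_T|,\qquad \mathbb ER\le N\omega(\delta)+o(N).
$$
The variable $\mathrm{tr}(\Sigma-\bar\Sigma)$ is centred, so the case $T=I$ gives $\mathbb E|\mathrm{tr}(\Sigma-\bar\Sigma)|\le2\mathbb ER$. The other cases give $|\mathrm{tr}\,B(\Sigma-\bar\Sigma)|\le2R+|\mathrm{tr}(\Sigma-\bar\Sigma)|$. By (10),
$$
\mathbb E\max_{B\in\mathcal B}|\mathrm{tr}\,B(\Sigma-\bar\Sigma)|=o(N). \tag{12}
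$$

*Step 3: identification.* We have $\langle\Phi\rangle\cdot B\langle\Phi\rangle=\langle\Phi\cdot B\Phi\rangle-\mathrm{tr}(B\Sigma)$. Thus (11) and (12) show that $Q^\ell=A^\ell A'^{\ell\,\mathsf T}$ satisfies $\mathbb E\,\nu(Q^\ell-\mathbb EQ^\ell)\to0$. In (C) they also show that $S\cdot S'\to q_S$ in probability.

The matrix $\mathbb EQ^\ell$ has bounded norm and is invariant under relabelling. Its diagonal entries in block $j$ therefore tend to $q_j$. Its off-diagonal entries are constant on each pair of blocks, hence $O(1/k)$. So $|\mathbb EQ^\ell-D^\ell(q)|^2=o(k)$.

Finally, $|\theta-\theta'|\le2/k$ within a cell. All hypotheses of Proposition 1(ii) hold in probability. ∎

### 2.4 The information in one more sample

Fix a regular point and write $K=K(q(\alpha,h))$. By Propositions 1(i) and 2, any fixed number of replicas satisfy
$$
\big(f_{W^{(a)}}(x_{\rm new})\big)_a\ \xrightarrow{\ \text{law}\ }\ \big(\sqrt K\,V+\sqrt{\rho-K}\,G_a\big)_a , \tag{13}
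$$
with $V$ and the $G_a$ independent standard Gaussians.

The mixed moments of the predictive probabilities $\langle P_{\rm out}(y|f_W(x_{\rm new}))\rangle$ are averages over replicas. By (13), these probabilities converge jointly in law to $\mathbb E_GP_{\rm out}(y|\sqrt K\,V+\sqrt{\rho-K}\,G)$. The bracket in (7) thus tends to $I_{\rm out}(K)$. By concavity in the number of samples,
$$
I(\alpha',h)\le I(\alpha,h)+(\alpha'-\alpha)\,I_{\rm out}\big(K(q(\alpha,h))\big)\qquad\text{for all }\alpha'\ge0. \tag{14}
$$

### 2.5 Lower and upper matching bounds

We now derive (8) from (9) and (14). A translation of $h$ preserves every property that we use, so we take $h=0$.

**Lower bound.** For each integer $p$, choose a smooth concave function $I_p\le I_{\rm den}$ on the box $\{0<r_j<p\}$. We require that it tends to $-\infty$ at the boundary, and that $I_p\to I_{\rm den}$ pointwise. To construct it, mollify $I_{\rm den}$, subtract a small constant, and subtract $p^{-1}\sum_j(r_j^{-1}+(p-r_j)^{-1})$. Let $i_p$ be the value of (5) with $I_p$ in place of $I_{\rm den}$.

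For $0\le s<\alpha$ put $\lambda_s=1-s/\alpha$ and
$$
F(s)=\min_r\{I(s,\lambda_sr)-\lambda_sI_p(r)\}.
$$
The function $F$ is continuous, $F(0)\ge0$, and $\limsup_{s\uparrow\alpha}F(s)\le I(\alpha,0)$.

Let $s>0$, let $r$ be a minimizer, and set $h=\lambda_sr$. The concave function $I(s,\cdot)$ is touched from below at $h$ by a smooth function. So $(s,h)$ is regular, and $q=q(s,h)$ satisfies $e(q)=\nabla I_p(r)$. For $s'<s$, use the point $h/\lambda_{s'}$ in the minimum and apply (14):
$$
F(s')\le F(s)-\frac{s-s'}\alpha\Big[\alpha I_{\rm out}(K(q))+I_p(r)-r\cdot e(q)\Big]+o(s-s').
$$
By concavity, $r$ maximizes $I_p(r)-r\cdot e(q)$, so the bracket is at least $i_p$. The lower left derivative of $F$ is therefore at least $i_p/\alpha$ everywhere on $(0,\alpha)$. Hence $I(\alpha,0)\ge i_p$.

Take a subsequence along which the minimizers defining $i_p$ converge to some $q$. For each fixed $r>0$,
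$$
\liminf_p i_p\ge I_{\rm den}(r)-r\cdot e(q)+\alpha I_{\rm out}(K(q)).
$$
Taking the supremum over $r$ gives $I(\alpha,0)\ge i(\alpha)$.

**Upper bound.** Let $U$ be uniform on the unit cube, and put
$$
I^\eta(s,h)=\mathbb E\,I(s,h+\eta U),\qquad q^\eta(s,h)=\mathbb E\,q(s,h+\eta U).
$$
For $s>0$ we have $\nabla_hI^\eta=e(q^\eta)$. This gradient is continuous in $(s,h)$, being an average of difference quotients of $I$.

By (3), $K$ is a power series with non-negative coefficients. The $q_j(s,h+\eta U)$ are non-negative and non-decreasing in $U$. Applying (F4) to each monomial gives $\mathbb EK(q(s,h+\eta U))\ge K(q^\eta(s,h))$. We average (14) over $U$ and use that $I_{\rm out}$ is concave and non-increasing:
$$
I^\eta(s,h)-I^\eta(s',h)\le(s-s')\,I_{\rm out}\big(K(q^\eta(s',h))\big),\qquad0<s'<s. \tag{15}
$$

Fix $q$ with $\mathcal C(q)<\infty$, and fix $\epsilon>0$. Define
$$
F(s)=\max_{h\ge0}\Big\{I^\eta(s,h)-h\cdot e(q)-\epsilon\sum_jh_j\Big\}.
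$$
The maximum exists because $I^\eta(s,h)\le I_{\rm den}(h)+C(s+\eta)$. The function $F$ is Lipschitz, and $F(0)\le\mathcal C(q)+C\eta$.

At a maximizer $h$, the right derivatives are non-positive. This gives $q_j^\eta(s,h)\ge\tilde q_j:=(q_j-2\epsilon/\beta_j)_+$. By (15) and the continuity of $q^\eta$, the upper left derivative of $F$ is at most $I_{\rm out}(K(\tilde q))$. Hence
$$
I^\eta(\alpha,0)\le F(\alpha)\le\mathcal C(q)+C\eta+\alpha I_{\rm out}(K(\tilde q)).
$$
Let $\eta,\epsilon\to0$ and minimize over $q$. This proves (8).

### 2.6 Removing the simplifications

The limit (8) is the same for all sequences of cells and all subsequences. The convergence is therefore uniform over the cells, and so is (13).

Let $\xi$ be the label of the cell containing $W$, with one extra value for weights outside the retained cells. Then $H(\xi)=o(N)$. The extra value has vanishing probability and contributes $o(N)$ to $I(W;\mathcal D|\xi)$, since the alphabet is finite and $\mathbb E|\Phi|^4=O(N^2)$. So (8) holds for the original prior.

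Now let $P_{\rm out}$ satisfy (h4). Quantize $Y$ with a finite partition into intervals, then replace the result by a uniform symbol with small probability. The output $\hat Y$ defines a simple channel, whose quantities we mark with a hat. Mutual information is the supremum over such quantizations, so $\eta:=I_{\rm out}(0)-\hat I_{\rm out}(0)$ can be made arbitrarily small.

Write $f=f_W(x)$. It tends in law to $\mathcal N(0,\rho)$, with uniformly integrable square. Hence $I(f;\hat Y)\to\hat I_{\rm out}(0)$ and $I(f;Y)\to I_{\rm out}(0)$. For finite alphabets this is immediate. For $\Delta>0$, write
$$
I(f;Y)=I(\varphi(f,\zeta);Y)-I(\varphi(f,\zeta);Y|f)
$$
and use (F2). The first term converges. The second is the mean of a function of $f$ that is continuous almost everywhere and grows at most quadratically.

For any Markov chain $\mathcal F\to f\to Y\to\hat Y$,
$$
0\le I(f;Y|\mathcal F)-I(f;\hat Y|\mathcal F)=I(f;Y|\hat Y,\mathcal F)\le I(f;Y|\hat Y)=\eta+o(1). \tag{16}
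$$
Replacing the labels one at a time therefore changes $I(W;\mathcal D)/N$ by at most $\alpha\eta+o(1)$. The same inequality for the scalar channel gives $0\le I_{\rm out}-\hat I_{\rm out}\le\eta$, and so $|i-\hat i|\le\alpha\eta$.

Letting $\eta\to0$ proves (8) for $P_{\rm out}$. The case $h=0$ is Theorem 1. ∎

## 3 Proofs of the limits of optimal errors

### 3.1 Generalization error

Each minimizer in (5) gives an affine function that touches $i$ from above at $\alpha$. Hence $I_{\rm out}(K(q))=i'(\alpha)$, which determines $K^*$ by (F2).

Choose a degraded channel as in Section 2.6. Choose a small $h>0$ at which $\hat i(\alpha,\cdot)$ is differentiable. Consider three collections of observations, each including $x_{\rm new}$:

- $\mathcal F_0$ is the true training set;
- $\mathcal F_1$ is the degraded training set, the side information of strength $h$, and $\xi$;
- $\mathcal F_2$ is their union.

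Put $\iota_a=I(W;Y_{\rm new}|\mathcal F_a)$, where $Y_{\rm new}$ comes from the true channel. By concavity in the number of samples, $\iota_0\to i'(\alpha)$. For the same reason, the limit points of $\iota_2$ are supergradients of $i(\cdot,h)$ at $\alpha$.

Let $\hat K$ be the overlap in (13) for the degraded problem. By Section 2.4 and (16), $\iota_1$ is within $\eta+o(1)$ of $\hat I_{\rm out}(\hat K)$. By (14), this number is a supergradient of $\hat i(\cdot,h)$ at $\alpha$.

As $\eta,h\to0$, the concave functions $i(\cdot,h)$ and $\hat i(\cdot,h)$ converge to $i$. Their supergradients at $\alpha$ therefore converge to $i'(\alpha)$. Thus, letting first $N\to\infty$ and then $\eta,h\to0$,
$$
\hat K\to K^*,\qquad I(Y_{\rm new};\mathcal F_2|\mathcal F_a)=\iota_a-\iota_2\to0\quad(a=0,1).
$$
By Pinsker's inequality, the three conditional laws of $Y_{\rm new}$ become close in expected total variation. Since $Y_{\rm new}^2$ is uniformly integrable, the three conditional means become close in $L^2$.

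It remains to compute the error given $\mathcal F_1$. Let $\bar\varphi(z)=\mathbb E\varphi(z,\zeta)$, and let $W'$ be a replica for $\mathcal F_1$. By (13) and uniform integrability,
$$
\mathrm{mmse}(Y_{\rm new}|\mathcal F_1)=\mathbb EY_{\rm new}^2-\mathbb E\big[\bar\varphi(f_W(x_{\rm new}))\,\bar\varphi(f_{W'}(x_{\rm new}))\big]\to\mathcal E(\hat K).
$$
The Hermite expansion of $\bar\varphi$ shows that $\mathcal E$ is continuous. This proves the first part of Theorem 2.

### 3.2 Estimation error

In (A) and (B), $I_{\rm den}$ is a sum of scalar concave functions. For $\mathcal C(q)<\infty$, the map
$$
h\mapsto\sup_{r\ge0}\{I_{\rm den}(h+r)-r\cdot e(q)\}
$$
is therefore differentiable, with partial derivatives $\min\{e_j(q),\beta_jI_{P_0}'(h_j)\}$. Wherever $i(\alpha,\cdot)$ is differentiable, these are also its partial derivatives, for any minimizer $q$ in (8).

The function minimized in (8) is lower semicontinuous and converges uniformly as $h\to0$. Its minimizers thus tend to $q^*$. Since $I_{P_0}'(0)=\frac12$, the gradient tends to $e(q^*)$. Now (F1) and the convergence of gradients of concave functions give the second part of Theorem 2. ∎

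### 3.3 Proof of Corollary 1

Let $X'$ be an independent copy of a random vector $X$. Bounding relative entropy by the logarithm of the second moment of the likelihood ratio gives
$$
I(X;\sqrt rX+Z)\ge\frac r2\,\mathbb E|X|^2-\ln\mathbb E\,e^{rX\cdot X'} . \tag{17}
$$
Let $r^\circ$ and $q^\circ$ be obtained from $r$ and $q$ by setting the last-layer coordinates $r_v,q_v$ to zero. We claim that
$$
\sum_v\beta_v\Big(\frac{r_v}2-Cr_v^2\Big)\le I_{\rm den}(r)-I_{\rm den}(r^\circ)\le\sum_v\beta_v\frac{r_v}2 . \tag{18}
$$
The upper bound follows from (F1). In (A) and (B), the lower bound holds term by term: it follows from (17) and (h1) for small $r_v$, and it is trivial for larger $r_v$.

In (C), write each Gaussian block as $O_vW_{0,v}$, with $O_v$ Haar orthogonal and $W_{0,v}$ an independent Gaussian matrix. The matrix $S$ depends only on the $W_{0,v}$. The middle term of (18) is therefore at least the normalized information in the observations of the blocks, conditionally on the $W_{0,v}$.

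For a $p\times p$ Haar matrix, $\mathbb Ee^{O\cdot M}\le e^{C|M|^2/p}$. This follows from Jensen's inequality applied to the polar decomposition of a Gaussian matrix. The logarithm in (17) is then at most $Cr_v^2|W_{0,v}W_{0,v}^{\mathsf T}|^2/k$, whose mean is $O(r_v^2N)$. This proves (18).

From (18) we get $\mathcal C(q)\ge\mathcal C(q^\circ)+cq_{\max}^2$. On the other hand, $K(q)-K(q^\circ)\le q_{\max}^3$ and $K(q^\circ)\le\rho-g_L(1)$. Concavity and $I_{\rm out}(\rho)=0$ give
$$
I_{\rm out}(K(q^\circ))-I_{\rm out}(K(q))\le\frac{I_{\rm out}(0)}{g_L(1)}\,\big(K(q)-K(q^\circ)\big).
$$
Every minimizer therefore satisfies
$$
cq_{\max}^2\le C\alpha\,\big(K(q)-K(q^\circ)\big)\le C\alpha q_{\max}^3 . \tag{19}
$$
This is the stated alternative. Since $q_{\max}\le1$, it forces $q_{\max}=0$ for small $\alpha$.

If $q_{\max}=0$, the function minimized in (5) is at least $\alpha I_{\rm out}(\rho-g_L(1))$. The point $q_j=(1-\epsilon)\rho_j$ has a smaller slope in $\alpha$ when $\epsilon$ is small. It has finite cost, because $I_{\rm den}$ grows at most logarithmically. Hence $q_{\max}>0$ for large $\alpha$.

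In (A) and (B), $i$ is concave, $i(0)=0$ and $i(\alpha)\le\alpha I_{\rm out}(K(0))$. Equality therefore holds exactly on an interval $[0,\alpha_{\rm sp}]$, and $0<\alpha_{\rm sp}<\infty$ by the above. Inside this interval $K^*=K(0)$. Beyond it $q_{\max}>0$, and (19) gives $K^*-K(0)\ge c/\alpha^3$. ∎

## Appendix: Proof of Proposition 1

### A.1 Bounds on graph sums

Place tensors on the vertices of an acyclically oriented graph, and view each as an operator from its incoming to its outgoing legs. The contracted network is a composition of these operators, tensored with identities. Its norm is thus at most the product of their norms. We call this the *network bound*.

A tensor whose legs all point the same way contributes its Euclidean norm. A diagonal tensor with diagonal $w$ contributes $\max_i|w_i|$ if it has both incoming and outgoing legs.

Let $\Gamma$ be a fixed multigraph, possibly with loops. Each vertex $a$ has an index $i_a$ taking at most $Ck$ values, and a weight $w_a$ bounded by $C$. Each edge $e=ab$ has a matrix with $\|M_e\|\le C$. Put
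$$
\mathrm{val}(\Gamma)=\sum_{(i_a)}\prod_aw_a(i_a)\prod_{e=ab}M_e(i_a,i_b).
$$

**Lemma 2.** *Let $\Gamma$ be connected and bridgeless, with at least one edge.*

*(a) For every edge $e$, $\ |\mathrm{val}(\Gamma)|\le C'\sqrt k\,|M_e|$.*

*(b) Suppose that all vertices, except possibly one, have degree at least $3$, and that all matrix entries are bounded by $\epsilon$. Then $|\mathrm{val}(\Gamma)|\le C'\epsilon k$.*

*Proof.* Decompose $\Gamma$ into its 2-connected pieces, counting each loop as a piece. Let $e=st$ be an edge of a piece that is not a loop. By [25], the vertices of the piece can be ordered from $s$ to $t$ so that every other vertex has an earlier and a later neighbour. Orient the edges accordingly.

Fix $i_s$, and absorb the row $M_e(i_s,\cdot)$ into the weight of $t$. By the network bound, the sum over the other indices of the piece is at most $C'|M_e(i_s,\cdot)|$. The same bound is obvious for a loop.

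In particular, a piece attached to the rest at a single vertex can be summed out, leaving a bounded weight on that vertex. Sum out all pieces except the one containing $e$, and then sum over $i_s$. This proves (a). It also gives $|\mathrm{val}(\Gamma)|\le C'k$.

For (b), choose a piece attached at a single vertex $s$, such that all its other vertices have degree at least $3$. If $\Gamma$ has only one piece, take for $s$ the exceptional vertex. There are three cases.

*The piece is a loop.* It leaves a weight $O(\epsilon)$ on $s$, which suffices.

*The piece has two parallel edges.* Replace them by their entrywise product. This matrix has bounded operator norm and Euclidean norm $O(\epsilon\sqrt k)$. No bridge appears, since the piece is not just a double edge. Now apply (a).

*The piece is a simple graph.* Order it as above. Let $b$ be the first vertex with at least two earlier neighbours, and let $a$ be the last of these neighbours. Then $a\ne s$, and $a$ has exactly one earlier neighbour. It therefore has a later neighbour other than $b$.

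Move $b$ to the position just after $a$, which does not change the orientation. Now $b$ is not last, so $b\ne t$. Hence both $a$ and $b$ have an incoming and an outgoing edge other than $ab$. Merge $a$, $b$ and the edge $ab$ into one tensor. As an operator it is diagonal in $(i_a,i_b)$, with entries $O(\epsilon)$. By the network bound, the piece leaves a weight $O(\epsilon)$ on $s$. ∎

### A.2 The Wick network

The Wick product $\diamond$ is the bilinear product of polynomials defined by
$$
\prod_i\mathrm{He}_{a_i}(x_i)\diamond\prod_i\mathrm{He}_{b_i}(x_i)=\prod_i\mathrm{He}_{a_i+b_i}(x_i).
$$
For a tensor $T$, put $[T]=\sum T_{i_1\dots i_p}\,x_{i_1}\diamond\dots\diamond x_{i_p}$. Then $[T]\diamond[T']=[T\otimes T']$. The diagram formula [24, Theorem 3.12] states that $\mathbb E\prod_a[T_a]$ is the sum of the contractions along all pairings of the legs that have no pair inside a single $T_a$.

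Fix $m\ge3$. Let $c^m_{\ell,p}=c_{\ell,p}$ for $p<m$, let $c^m_{\ell,m}=(\sum_{p\ge m}c_{\ell,p}^2)^{1/2}$, and let the higher coefficients vanish. The corresponding polynomial $\sigma_\ell^m$ has norm $1$ and tends to $\sigma_\ell$ in $L^2$. Define
$$
\tilde u^0=x,\qquad\tilde z^\ell=A^\ell\tilde u^{\ell-1},\qquad
\tilde u^\ell_i=\sum_p\frac{c^m_{\ell,p}}{\sqrt{p!}}(\tilde z_i^\ell)^{\diamond p},\qquad
\tilde f^m_W=\frac1{\sqrt k}\sum_iv_i\tilde u_i^L .
$$

For $\ell\ge1$ and a vector $w$, the variable $w\cdot\tilde u^\ell$ is a linear combination of finitely many terms $[T_{\tau,w}]$. Here $\tau$ is an ordered tree with its root at level $\ell$ and its leaves at level $0$. A vertex of level $\ell'$ with $p$ children contributes a factor $c^m_{\ell',p}/\sqrt{p!}$ to the coefficient.

The tensor $T_{\tau,w}$ is built as follows. Each internal vertex carries a diagonal tensor, with diagonal $w$ at the root and $1$ elsewhere. Each edge below a vertex of level $\ell'$ carries $A^{\ell'}$. The leaves are the free legs.

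Orienting the tree away from the root gives
$$
|T_{\tau,w}|\le|w|\,\big(1+\max_\ell\|A^\ell\|\big)^C. \tag{20}
$$
If there are at least two leaves, every internal vertex has at least two children. In that case, on $\mathcal G_N^0$,
$$
\|T_{\tau,w}\|\le C\max_i|w_i|\quad\text{for every split of the leaves into non-empty incoming and outgoing sets.} \tag{21}
$$
To see this, choose two different subtrees of the root, one with an incoming leaf and one with an outgoing leaf. Direct a path from the first leaf through the root to the second. Each remaining subtree hangs from this path. Join it to one of its leaves by a path directed as that leaf requires, and repeat. Every internal vertex then has an incoming and an outgoing leg, so the network bound gives (21).

**Lemma 3.** *Fix $m$. Let $F_{a,b}$ be finitely many variables, each of the form $\tilde z_i^\ell$ or $\tilde f^m$ for some weights in $\mathcal G_N^0$. Then $\mathbb E_x\prod_a(F_{a,1}\diamond\dots\diamond F_{a,p_a})$ is uniformly within $o(1)$ of its value for centred jointly Gaussian variables with the same covariances.*

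*Proof.* Expand in tree tensors and use the diagram formula. Each diagram factorizes over its connected components. A component with at least three tree tensors contains one with two distinct neighbours. Order the component so that this tensor lies between those two. The root weights have bounded Euclidean norm and entries $o(1)$, so the component is $o(1)$ by (20) and (21).

The diagrams whose components all have size two add up to the Gaussian value. ∎

### A.3 Covariance of two Wick networks

Let $K^{m,m'}$ be given by (3), with $c_{\ell,p}^2$ replaced by $c^m_{\ell,p}c^{m'}_{\ell,p}$. It tends to $K$ as $m,m'\to\infty$.

**Lemma 4.** *If $W,W'\in\mathcal G_N^0$ satisfy the hypotheses of Proposition 1(ii), then $(\tilde f_W^m,\tilde f_{W'}^{m'})\to K^{m,m'}(q)$.*

*Proof.* Write $Q^\ell=A^\ell A'^{\ell\,\mathsf T}$ and $M=Q^\ell-D^\ell(q)$. Since $\|M\|\le C$, each column has at most $C^2/\epsilon^2$ entries of modulus above $\epsilon$. Suppose that $r$ rows contain such an entry. Then we can select $r\epsilon^2/C^2$ of these entries in distinct rows and columns, so $r\epsilon^3/C^2\le k_\ell\,\nu(M)=o(k)$.

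Let $\epsilon\to0$ slowly, and separate these rows from the others. This gives
$$
Q^\ell=D^\ell(q)+R^\ell+F^\ell, \tag{22}
$$
where all three matrices have bounded norm, $R^\ell$ has entries $o(1)$, and $|F^\ell|^2=o(k)$.

*Low degrees.* When $L=1$, the linear term is $c_1^2\,\theta\cdot\theta'\to c_1^2$. The quadratic term is $c_2^2\,S\cdot S'=c_2^2k^{-1}\sum_{i,j}v_iv_jQ_{ij}^2$. In (C) it tends to $c_2^2q_S$. If $\gamma=0$, the net in $\mathcal B_1$ shows that $M$ has nuclear norm $o(k)$. Then $|M|^2=o(k)$, and the term tends to $c_2^2\sum_v\pi_vv^2q_v^2$. In all remaining terms, in every regime, each root has at least three children.

*The graphs.* Each remaining term is indexed by two trees $\tau,\tau'$ and a bijection between their leaves. After summing over the leaf indices, it equals a constant times $\mathrm{val}(\Gamma)/k$. The graph $\Gamma$ consists of the internal vertices of the two trees, joined at level $1$ by *cross edges* carrying $Q^1$. The roots have weights $v_i$. This graph is connected and bridgeless, because each root has at least two children and every leaf is matched to the other tree.

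*Reduction.* We treat the levels $\ell=1,\dots,L$ in turn. At level $\ell$, expand every cross edge of that level by (22). Terms containing $F^\ell$ are negligible by Lemma 2(a). In the other terms, contract the edges carrying $D^\ell(q)$ and absorb their diagonals into the vertex weights. An edge of this kind that has become a loop is absorbed in the same way.

For $\ell<L$, each resulting vertex of level $\ell$ has degree at least $3$, with one type of exception. An *exceptional* vertex is formed from one vertex of each tree and has only its two parent edges. Its weight is constant. Summing over its index replaces these two edges by a cross edge of level $\ell+1$ carrying $Q^{\ell+1}$.

These operations keep the graph connected and bridgeless. After level $L$, every remaining edge carries some $A^\ell$, $A'^\ell$ or $R^\ell$, and so has entries $o(1)$. Every vertex has degree at least $3$, except possibly the merged root. By Lemma 2(b), the term is negligible unless no edge remains.

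*Surviving terms.* No edge remains exactly when all vertices below level $L$ were exceptional and all cross edges carried $D^\ell(q)$. The bijection then comes from an isomorphism of rooted trees, and each isomorphism gives one such term.

For a given $\tau$ whose vertices have $p_a$ children, there are $\prod_ap_a!$ pairs consisting of an ordered tree $\tau'$ and an isomorphism. This cancels the factorials. A vertex of level $\ell$ with $p$ children thus contributes $c^m_{\ell,p}c^{m'}_{\ell,p}q_\ell^p$, with $q_{v_i}$ in place of $q_\ell$ at the root. Summing over $\tau$ gives the recursion (3). ∎

### A.4 Approximation

**Lemma 5.** *Under the prior, $\lim_{m\to\infty}\limsup_N\mathbb E(f_W(x)-\tilde f_W^m(x))^2=0$.*

*Proof.* Let $\delta_\ell(m)=\limsup_N\mathbb E(u_1^\ell-\tilde u_1^\ell)^2$. We show by induction that $\delta_\ell(m)\to0$ as $m\to\infty$, and that $\|\tilde u_1^\ell\|^2\to1$ in $L^1$ for fixed $m$. Both hold for $\ell=0$.

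Write $z=z_1^\ell$ and $\tilde z=\tilde z_1^\ell$. The first row of $W^\ell$ is independent of the lower layers, so
$$
\mathbb E(z-\tilde z)^2=\mathbb E(u_1^{\ell-1}-\tilde u_1^{\ell-1})^2.
$$
All moments of $z$ are bounded, by (h1), (h2) and induction on the layer. All moments of the Wick variables are bounded, by (20) and the diagram formula.

Given the lower layers, $\|\tilde z\|^2$ is a quadratic form in the first row of $A^\ell$. Its matrix is the Gram matrix of $\tilde u^{\ell-1}$. This matrix has bounded norm with high probability by (20), and its normalized trace tends to $1$. Hence $\|\tilde z\|^2\to1$ in probability.

By Lemma 3, $\tilde z$ is asymptotically standard Gaussian and $\mathbb E(\tilde z^{\diamond p}-\mathrm{He}_p(\tilde z))^2\to0$. Thus $\tilde u_1^\ell-\sigma_\ell^m(\tilde z)\to0$ in $L^2$, and $\|\tilde u_1^\ell\|^2\to1$.

Since $m$ is arbitrary, $z$ is also asymptotically standard Gaussian. Every limit law of $(z,\tilde z)$ therefore has standard Gaussian marginals. It follows that, for any Lipschitz function $\chi$,
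$$
\delta_\ell(m)^{1/2}\le2\|\sigma_\ell-\chi\|+\mathrm{Lip}(\chi)\,\delta_{\ell-1}(m)^{1/2}+\|\sigma_\ell-\sigma_\ell^m\| .
$$
Let $m\to\infty$ and then $\chi\to\sigma_\ell$. This completes the induction.

The errors $E_i=u_i^L-\tilde u_i^L$ are exchangeable, so
$$
\mathbb E(f_W-\tilde f_W^m)^2\le C\,\mathbb EE_1^2+\frac1k\Big(\sum_iv_i\Big)^2\,|\mathbb EE_1E_2| .
$$
For $L\ge2$, (h3) finishes the proof.

For $L=1$, expand $E_i=\sum_{p\ge0}t_p(|A_i|^2)(A_i\cdot x)^{\diamond p}/\sqrt{p!}$. The functions $t_0,t_1,t_2$ are smooth near $1$, since the Gaussian density is smooth in its variance. They vanish at $1$ because $m\ge3$.

Let $\eta$ be the largest of $\big||A_1|^2-1\big|$, $\big||A_2|^2-1\big|$ and $|A_1\cdot A_2|$. Then
$$
(E_1,E_2)=\sum_pt_p(|A_1|^2)\,t_p(|A_2|^2)\,(A_1\cdot A_2)^p=t_0'(1)^2(|A_1|^2-1)(|A_2|^2-1)+O(\eta^3+\eta^C),
$$
with $C\ge3$. Here we bound the terms $p\ge3$ by Cauchy–Schwarz when $\eta\le\frac12$, and we use the polynomial growth of $\sigma$ otherwise. The first term has mean zero, and $\mathbb E\eta^s=O(d^{-s/2})$. Hence $k\,|\mathbb EE_1E_2|=O(kd^{-3/2})\to0$. ∎

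### A.5 End of the proof

Lemma 4 with $W'=W$ gives
$$
\lim_{m,m'\to\infty}\ \limsup_N\ \sup_{W\in\mathcal G_N^0}\|\tilde f_W^m-\tilde f_W^{m'}\|=0 .
$$
By this and Lemma 5, we can choose $m_N\to\infty$ so slowly that
$$
\epsilon_N':=\mathbb E\|f_W-\tilde f_W^{m_N}\|^2\to0,\qquad
\lim_{m\to\infty}\limsup_N\sup_{W\in\mathcal G_N^0}\|\tilde f_W^m-\tilde f_W^{m_N}\|=0 .
$$
Let $\mathcal G_N$ be the set of $W\in\mathcal G_N^0$ with $\|f_W-\tilde f_W^{m_N}\|^2\le\sqrt{\epsilon_N'}$. It is invariant under relabelling, and its probability tends to $1$ by Markov's inequality. Moreover,
$$
\lim_{m\to\infty}\limsup_N\sup_{W\in\mathcal G_N}\|f_W-\tilde f_W^m\|=0 .
$$
Part (i) of Proposition 1 now follows from Lemma 3 and the method of moments. Part (ii) follows from Lemma 4. Finally, $\tilde f_W^m(x)$ has a bounded fourth moment for each fixed $m$, so Lemma 5 gives the uniform integrability of $f_W(x)^2$. ∎
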